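\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Poiss}{Poiss}
\DeclareMathOperator{\dvt}{d_{TV}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\An}{\mathfrak{A}_n}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\tent}{t_{\mathrm{ent}}}
\newcommand{\tfix}{t_{\mathrm{fix}}}
\newcommand{\tmax}{t_{\max}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
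\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Cutoff and limit profile without conjugacy invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Résumé}\end{center}
Nous montrons que tout mélange pseudo-aléatoire de $n$ cartes qui en déplace au plus $n^{1/7}$ à la fois présente un cutoff. Seuls l'entropie et les points fixes peuvent retarder le mélange, et dans le second cas le profil limite est poissonien.
\begin{center}\textbf{Rezumo}\end{center}
Ni montras, ke ĉiu pseŭdohazarda miksado de $n$ kartoj, kiu movas maksimume $n^{1/7}$ el ili samtempe, havas abruptan transiron. Nur la entropio kaj la fiksaj punktoj povas prokrasti la miksiĝon, kaj en la dua kazo la limesa profilo estas de Poisson.
\begin{center}\textbf{Abstract}\end{center}
We show that every pseudorandom shuffle of $n$ cards which moves at most $n^{1/7}$ of them at a time has a cutoff. Pseudorandomness is only required of single cards and of pairs of cards, and we assume neither conjugacy invariance nor reversibility. Only entropy and fixed points can delay mixing, and in the second case the limit profile is the Poisson profile of random transpositions.

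\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec1}

\subsection{Main results}

Let $\mu=\mu_n$ be a probability measure on the symmetric group $\Sn$, carried by permutations of the same sign. Let $g,g_1,g_2,\dots$ be independent with law $\mu$, and let $X_t=g_t\cdots g_1$. We write $U_t$ for the uniform measure on the coset of $\An$ which contains $X_t$, and
\[
d(t)=\dvt\left(\mu^{*t},U_t\right).
\]
This is a non-increasing function of $t$. Non-integer times are rounded down. Throughout the article $n$ is large, $[n]=\{1,\dots,n\}$ and $L=\log n$.

Teyssier \cite{Tey20} found the limit of $d(t)$ inside the cutoff window for random transpositions. He predicted that the same Poisson profile would appear for many other shuffles whose fixed points are the last thing to mix. The general results obtained since then require $\mu$ to be invariant under conjugation. We replace this invariance by conditions on one and two cards.

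Let $\supp g$ be the set of points moved by $g$, and set
\[
K(i,j)=\bbP(g(i)=j),\qquad N(i,j)=\bbP(i,j\in\supp g),\qquad p=\max_i\bbP(i\in\supp g).
\]
Let $\gamma$ be the spectral gap of a single card, that is, the minimum of $\langle (I-K)v,v\rangle$ over unit vectors $v\in\bbR^n$ of sum zero.

\begin{defn}\label{def}
The shuffle is \textbf{diffuse} if, for some integer $2\le s=s(n)\le n^{1/7}$:
\begin{enumerate}
\item[(D1)] $g$ moves at most $s$ points;
\item[(D2)] $p\ge 1/n$ and $\gamma\ge p/L$;
\item[(D3)] for every $S\subset[n]$,
$\displaystyle\sum_{i,j\in S,\ i\ne j}N(i,j)\le p|S|\left(\frac{s|S|}{n}+\frac{1}{sL^{20}}\right)$.
\end{enumerate}
It is \textbf{pseudorandom} if it is diffuse and $K-(1-\gamma)I$ has operator norm $o(\gamma/L)$ on the vectors of sum zero. It is \textbf{balanced} if (D1) holds, $p\ge1/n$, and for all $i\ne j$,
\[
K(i,j)=\frac{p}{n-1}\qquad\text{and}\qquad N(i,j)\le\frac{ps}{n}.
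\]
\end{defn}

Balanced shuffles are pseudorandom, with $\gamma=pn/(n-1)$. The condition $p\ge 1/n$ only rules out shuffles which almost never move.

A deck may fail to be mixed because some cards have not been touched, or because too little randomness has entered it. With $H$ denoting Shannon entropy, the two corresponding times are
\[
\tfix=\frac{\log n}{\gamma},\qquad
\tent=\min\left\{t\ :\ H(X_t)\ge\log n!-n^{2/3}\right\}.
\]
Our main theorem says that a pseudorandom shuffle meets no other obstacle.

\begin{thm}\label{thm1}
Every pseudorandom shuffle has a cutoff at $t_*=\max(\tfix,\tent)$: for all $0<\epsilon<1$,
\[
d\big((1-\epsilon)t_*\big)\xrightarrow[n\to\infty]{}1\qquad\text{and}\qquad d\big((1+\epsilon)t_*\big)\xrightarrow[n\to\infty]{}0 .
\]
If moreover $\limsup \tent/\tfix<1$, then for every $c\in\bbR$,
\begin{equation}\label{profile}
d\left(\frac{\log n+c}{\gamma}\right)\xrightarrow[n\to\infty]{}\dvt\left(\Poiss(1+e^{-c}),\Poiss(1)\right).
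\end{equation}
\end{thm}

When entropy is the bottleneck, diffuseness alone is enough, and the window is negligible even compared with $\tfix$.

\begin{thm}\label{thm2}
Consider a diffuse shuffle with $\tent\ge\tfix$. Then for all $\epsilon>0$,
\[
d(\tent-1)\xrightarrow[n\to\infty]{}1\qquad\text{and}\qquad d(\tent+\epsilon\,\tfix)\xrightarrow[n\to\infty]{}0 .
\]
\end{thm}

Since $H(X_t)\le tH(\mu)$, this applies as soon as $\limsup H(\mu)/(n\gamma)<1$. In the other direction, entropy is never the bottleneck for a balanced shuffle with small moves.

\begin{thm}\label{thm3}
Every balanced shuffle with $s=o(\log n/\log\log n)$ satisfies \eqref{profile}.
\end{thm}

\paragraph{Examples}
\begin{enumerate}
\item Suppose that (D1) holds, that $p\ge 1/n$, and that $\mu$ is invariant under conjugation by \emph{some} $2$-transitive subgroup of $\Sn$. Then the shuffle is balanced, because $K$ and $N$ are constant off the diagonal and $\sum_{i\neq j}N(i,j)\le (s-1)np$. So it has a cutoff.

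\item For instance, let $n$ be prime, pick a uniform arithmetic progression of length $s$ modulo $n$, and rotate the cards lying on it. This shuffle has at most $n^2$ generators, and it has a cutoff for every $2\le s\le n^{1/7}$. If $s=o(\log n/\log\log n)$, it has the Poisson profile. If $s\ge3\log n$, then $\tent\ge(1/2-o(1))n$ while $\tfix\le n/3$, so the left-hand side of \eqref{profile} tends to $1$. The range of Theorem \ref{thm3} is therefore optimal up to the factor $\log\log n$.

\item No symmetry is needed. Take any Steiner system on $[n]$ with blocks of size $s\le n^{1/7}$, in which every pair lies in exactly one block. Applying a uniform $s$-cycle to a uniform block is a balanced shuffle.

\item Fix a conjugacy class with support size $s\le n^{1/7}$. Draw $m\ge ns^3L^{42}$ independent uniform elements from it, and let $\mu$ be their empirical measure. By the matrix Bernstein inequality \cite{Tro}, with high probability $K$ and the off-diagonal part of $N$ are within
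\[
O\left(\sqrt{s^3L/(nm)}+sL/m\right)=o\left(1/(nL^{20})\right)
\]
of their means in operator norm. On this event the shuffle is pseudorandom, so these random Cayley graphs have a cutoff with high probability.
\end{enumerate}

\paragraph{Limitations and conjectures}
We do not compute $\tent$ in closed form. In the entropic regime the cutoff is proved without locating it more explicitly. Our hypotheses also exclude Cayley graphs of bounded degree, so we do not settle Peres' conjecture on transitive expanders (see \cite{LS}). We conjecture that, for balanced shuffles, the cutoff persists for all $s=o(n)$, and that Theorem \ref{thm3} holds for $s=o(\log n)$.

\subsection{Links with previous results and idea of the proof}

\paragraph{Links with previous results}
The cutoff for random transpositions is due to Diaconis and Shahshahani \cite{DS}. It was extended to cycles of fixed length by Berestycki, Schramm and Zeitouni \cite{BSZ}, and to conjugacy classes of support $o(n)$ by Berestycki and Şengül \cite{BS}. The profile \eqref{profile} was obtained for transpositions in \cite{Tey20}, for cycles of length $o(n)$ by Nestoridi and Olesker-Taylor \cite{NOT}, and for all classes with a positive proportion of fixed points by Teyssier \cite{Tey26}. Jain and Sawhney \cite{JS} proved a hitting time version for transpositions. The results on general classes allow larger moves than ours, but all of them rely on conjugacy invariance.

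Without this invariance, cutoff on $\Sn$ has mostly been proved one model at a time. Examples are the adjacent transpositions, studied by Lacoin \cite{Lac} through monotonicity, and the star transpositions, whose profile was found by Nestoridi \cite{Nes} by simultaneous diagonalisation. Cutoff at a time dictated by entropy is known in other settings, such as random Cayley graphs of abelian groups \cite{HOT} and Rubik's cube \cite{Hou}. The closest results in spirit are the general criteria of Salez for chains of non-negative curvature \cite{Sal} and of Blachar, Hermon and Salez for abelian groups \cite{BHS}. We assume no curvature bound.

We borrow several ideas. The reduction to representations of low level in $L^1$, and the character identity which produces the Poisson law, come from \cite{Tey20}. The use of concentration of information to prove cutoff comes from \cite{Sal}. Comparing $k$ cards with one card on functions of zero sum is done for transpositions in \cite{Alo}, which builds on \cite{HKS}. Producing $3$-cycles as commutators is a classical device going back to Bochert, and we combine it with a path comparison in the manner of \cite{DSC}.

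\paragraph{Organisation of the article}
Section \ref{sec2} contains an approximation lemma for positive functions. In Section \ref{sec3} we bound the Fourier coefficients of a diffuse shuffle. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec4}, and Theorem \ref{thm3} in Section \ref{sec5}.

\paragraph{Idea of the proof}
Let $f_t=n!\,\mu^{*t}$. We want to replace $f_t$ by its projection $\Pi_Mf_t$ on the representations of level at most $M$, where $M$ is slightly smaller than $n/s^2$. The remainder cannot be handled term by term. At high levels we only have a weak bound on the Fourier coefficients, and it is far from beating the dimensions.

We first show that $\log f_t(X_t)$ is concentrated. Before $\tent$, this forces the distance to be close to $1$. At time $\tent$, it lets us remove a set of small probability and keep a density bounded by $\exp(O(n^{2/3}))$. The weak bound is then strong enough to kill the high levels of this truncated density.

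The truncation could however have changed the low levels. We show that it has not, by testing against squares of low-level functions. This gives
\[
f_t\approx\Pi_Mf_t .
\]
At low levels the cards move almost independently, and at time $t=(\log n+c)/\gamma$ we get
\[
\Pi_Mf_t(\sigma)\approx(1\pm\sgn\sigma)\,e^{-e^{-c}}\left(1+e^{-c}\right)^{\Fix(\sigma)},
\]
where $\Fix(\sigma)$ is the number of fixed points of $\sigma$. For Theorem \ref{thm3} we also need entropy to grow quickly. We obtain this by reordering moves which all pass through one position, which has the effect of rearranging a random set of cards.

\section{An approximation lemma for positive functions}\label{sec2}

In this section $\bbE$ and $\|\cdot\|_q$ refer to the uniform measure on a finite set, and $\Pi_V$ is the orthogonal projection on a space $V$ of real functions. The lemma says that if most of the mass of $f$ is nearly in $V$, then $f$ is close to its own projection on $V$. Nothing is assumed about the $L^2$ norm of the remaining mass.

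\begin{lemma}\label{approx}\textbf{(Approximation lemma)}
Let $V,W$ be spaces of functions such that $h^2\in W$ for all $h\in V$. Let $q\ge3$, $r=2q/(q-1)$ and $A\ge1$. Let $0\le\varphi\le f$ be functions, and set $\delta=\bbE[f-\varphi]$ and $R=\varphi-\Pi_V\varphi$. Assume that
\[
\|\Pi_Vf\|_q\le A,\qquad\|\Pi_Wf\|_q\le A,\qquad\|R\|_r\le1,\qquad\bbE[\varphi R^2]\le1 .
\]
Then
\[
\|f-\Pi_Vf\|_1\le\delta+\|R\|_r+4A\delta^{1/4}.
\]
\end{lemma}

\paragraph{Proof}
Note that $2<r\le3\le q$. For $h\in V$, Hölder's inequality gives
\begin{equation}\label{squares}
\bbE[fh^2]=\bbE[(\Pi_Wf)h^2]\le A\|h\|_r^2 .
\end{equation}
Let $P=\Pi_V\varphi$. By the triangle inequality in $L^2$ with weight $\varphi$, and since $\varphi\le f$,
\[
\|\varphi\|_3^{3/2}\le\bbE[\varphi P^2]^{1/2}+\bbE[\varphi R^2]^{1/2}\le\sqrt A\,\|P\|_r+1\le\sqrt A\left(\|\varphi\|_3+1\right)+1 .
\]
If $\|\varphi\|_3\ge1$, the right-hand side is at most $3\sqrt A\|\varphi\|_3$. So in every case $\|\varphi\|_3\le9A$, and $\|P\|_r\le10A$.

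Now take $h=\Pi_V(f-\varphi)=\Pi_Vf-P$, which satisfies $\|h\|_r\le11A$. By Cauchy--Schwarz with weight $f-\varphi$, and by \eqref{squares},
\[
\|h\|_2^2=\bbE[(f-\varphi)h]\le\delta^{1/2}\,\bbE[fh^2]^{1/2}\le11A^{3/2}\delta^{1/2}.
\]
The result follows from $f-\Pi_Vf=(f-\varphi)+R-h$. \qed

\section{Diffuse shuffles in the representations of the symmetric group}\label{sec3}

\subsection{Levels}

The facts about representations used here can be found in \cite{Sag}. For a partition $\lambda$ of $n$, let $\rho_\lambda$ be the corresponding real orthogonal irreducible representation, $d_\lambda$ its dimension and $\ch^\lambda$ its character. Let $\lambda'$ be the conjugate partition and $\lambda^*=(\lambda_2,\lambda_3,\dots)$. The \textbf{level} of $\lambda$ is $\ell(\lambda)=n-\max(\lambda_1,\lambda_1')$. If $\lambda_1=n-k$ then $d_\lambda\le\binom nkd_{\lambda^*}$, so that
\begin{equation}\label{dim}
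\sum_{\ell(\lambda)=k}d_\lambda^2\le\frac{2n^{2k}}{k!}.
\end{equation}

Norms of functions on $\Sn$ are taken with respect to the uniform measure, and $\|\cdot\|$ denotes the operator norm of a matrix. Set $\rho_\lambda(\mu)=\bbE\rho_\lambda(g)$. The density $f_t=n!\,\mu^{*t}$ decomposes as
\[
f_t=\sum_{k\ge0}f_{t,k},\qquad f_{t,k}(\sigma)=\sum_{\lambda_1=n-k}d_\lambda\Tr\left(\rho_\lambda(\mu)^t\rho_\lambda(\sigma^{-1})\right).
\]
Let $V_m$ be the span of the matrix coefficients of the representations of level at most $m$, and let $\Pi_m$ be the projection on $V_m$. This space is spanned by the functions which depend on $m$ values of $\sigma$, together with their products with $\sgn$. In particular $h^2\in V_{2m}$ for $h\in V_m$.

Since $g$ has constant sign and $\rho_{\lambda'}\simeq\sgn\otimes\rho_\lambda$, we have $\|\rho_{\lambda'}(\mu)\|=\|\rho_\lambda(\mu)\|$, and for $m\le n/3$,
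\begin{equation}\label{proj}
\Pi_mf_t=u_t\sum_{k=0}^mf_{t,k},
\end{equation}
where $u_t=1\pm\sgn$ is the density of $U_t$.

Let $\Omega_k$ be the set of $k$-tuples of distinct points of $[n]$. By Young's rule, the permutation representation $\bbR^{\Omega_k}$ contains only partitions with $\lambda_1\ge n-k$, and those with $\lambda_1=n-k$ appear with multiplicity $d_{\lambda^*}$.

Until the end of Section \ref{sec4}, the shuffle is diffuse. Let $r_i=\bbP(i\in\supp g)=1-K(i,i)$. Testing the definition of $\gamma$ on the centred indicator of $i$ gives $r_i\ge\gamma(1-1/n)$. As $\sum_ir_i\le s$, we obtain
\begin{equation}\label{rates}
\frac\gamma2\le r_i\le p\le L\gamma\le\frac{2Ls}{n}.
\end{equation}

\subsection{Low levels}

\begin{prop}\label{low}
If $\lambda_1=n-k$ with $1\le k\le n/(sL^4)$, then
\[
\|\rho_\lambda(\mu)\|\le\exp\big(-k\gamma(1-1/L)\big).
\]
If the shuffle is pseudorandom and $k$ is fixed, then $\|\rho_\lambda(\mu)-(1-k\gamma)I\|=o(\gamma/L)$.
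\end{prop}

\paragraph{Proof}
Let $v$ be a unit vector in a copy of $\rho_\lambda$ in $\bbR^{\Omega_k}$, and extend it by $0$ to $[n]^k$. Since $\rho_\lambda$ does not occur in $\bbR^{\Omega_{k-1}}$, the sum of $v$ over any one coordinate vanishes. The adjoint of $\rho_\lambda(\mu)$ acts by $(Tv)(x)=\bbE\,v(gx)$ for $x\in\Omega_k$.

Let $B=\sum_{a=1}^k(I-K)_a$, where $(I-K)_a$ acts on the $a$-th coordinate. Let $x^{a,g}$ be the tuple $x$ with $x_a$ replaced by $g(x_a)$. On $\Omega_k$ we have $Tv=(I-B)v+Ev$, where for $x,y\in\Omega_k$,
\[
E(x,y)=\bbE\Big[\mathbf 1_{gx=y}-\mathbf 1_{x=y}-\sum_{a=1}^k\left(\mathbf 1_{x^{a,g}=y}-\mathbf 1_{x=y}\right)\Big].
\]
Suppose that $g$ moves exactly $m$ coordinates of $x$. If $m\le1$, the expression in brackets vanishes. Otherwise the sum over $y$ of its absolute value is at most $2m\le2m(m-1)$. By (D3), the absolute row sums of $E$ are therefore at most
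\[
\eta_k=2pk\left(\frac{sk}{n}+\frac1{sL^{20}}\right).
\]
Transposing $E$ amounts to replacing $g$ by $g^{-1}$, so the same holds for columns. Hence $\|E\|\le\eta_k$.

Next, $\langle Bv,v\rangle\ge k\gamma$ because $v$ has sum zero in each coordinate, and $\|B\|\le2kp$. It follows that
\[
\|Tv\|\le\sqrt{1-2k\gamma+4k^2p^2}+\eta_k\le1-k\gamma+2k^2p^2+\eta_k .
\]
By \eqref{rates} and $sk/n\le L^{-4}$, we have $2k^2p^2+\eta_k=O(k\gamma/L^2)$, which proves the first claim. For the second one, $\|Bv-k\gamma v\|=o(\gamma/L)$ by pseudorandomness, and $\eta_k=o(\gamma/L)$ when $k$ is fixed. \qed

\medskip
To use Lemma \ref{approx} we need to control the low levels in $L^q$, and not only in $L^2$.

\begin{prop}\label{Lq}
Let $q\ge2$ be an even integer and let $\theta_t=n\exp(-\gamma t(1-1/L))$. For $1\le k\le n/(sL^4)$,
\[
\|f_{t,k}\|_q\le(2eq\,\theta_t)^k\,k^{-k/q}.
\]
\end{prop}

\paragraph{Proof}
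Let $\rho$ be the representation on $\bbR^{\Omega_k}$, decomposed orthogonally into irreducibles. Let $Y$ act as $(d_\lambda/d_{\lambda^*})\rho_\lambda(\mu)^t$ on each copy of each $\rho_\lambda$ with $\lambda_1=n-k$, and as $0$ on the other components. Then $f_{t,k}(\sigma)=\Tr(Y\rho(\sigma^{-1}))$, and $\|Y\|\le\theta_t^k/k!$ by Proposition \ref{low}. If $J$ is the projection on the invariant vectors of $\rho^{\otimes q}$, we get
\[
\|f_{t,k}\|_q^q=\Tr\left(Y^{\otimes q}J\right)\le\|Y\|^q\operatorname{rank}J .
\]
The rank of $J$ is the number of orbits of $\Sn$ on $\Omega_k^q$. An orbit is determined by the partition of the $qk$ coordinates according to their values, and this partition has $b\ge k$ blocks. Choosing the first element of each block, and then a block for every other element, gives
\[
\operatorname{rank}J\le\sum_{b=k}^{qk}\binom{qk}{b}b^{\,qk-b}\le2^{qk}(qk)^{(q-1)k}.
\]
We conclude with $k!\ge(k/e)^k$. \qed

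\subsection{High levels}

\begin{prop}\label{high}
If $\ell(\lambda)=k\ge n/(sL^4)$, then $\|\rho_\lambda(\mu)\|\le\exp\big(-k\gamma/(sL^{15})\big)$.
\end{prop}

\paragraph{Proof}
Fix a unit vector $v$ and set $|x|_v=\|\rho_\lambda(x)v-v\|$ for $x\in\Sn$. This quantity is subadditive, invariant under inversion, and at most $2$. Let
\[
\mathcal E=\bbE\,|g_1^{-1}g_2|_v^2=2\left(1-\|\rho_\lambda(\mu)v\|^2\right),
\]
and let $\mathcal E_3$ be the average of $|x|_v^2$ over all $3$-cycles $x$. We bound $\mathcal E_3$ from below, and then from above in terms of $\mathcal E$.

\medskip
\emph{Step 1: uniform $3$-cycles.} By Schur's lemma and the formula for the character of a $3$-cycle \cite{Ing},
\[
1-\frac{\mathcal E_3}{2}=\frac{\ch^\lambda((1\,2\,3))}{d_\lambda}=\frac{3}{n(n-1)(n-2)}\left(\sum_{(i,j)\in\lambda}(j-i)^2-\binom n2\right).
\]
In a given row, the boxes with $j\ge i$ have contents $j-i=0,1,\dots,a$, for some $a<n-k$. In a given column, the boxes with $j<i$ have contents $-1,\dots,-a$, for some $a<n-k$. In both cases the mean square of the contents is at most $(n-k)^2/3$. So the character ratio is at most $(n-k)^2/((n-1)(n-2))\le1-k/n+O(1/n)$, and
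\begin{equation}\label{E3low}
\mathcal E_3\ge k/n .
\end{equation}

\medskip
\emph{Step 2: commutators.} Let $\mu_i$ be the law of $g$ given that $i\in\supp g$. Take independent $g,g'\sim\mu_i$ and $h,h'\sim\mu$. Call this quadruple good if $\supp g\cap\supp g'=\{i\}$ and the five other pairs of supports are disjoint. In that case, with $x=h^{-1}g$ and $x'=h'^{-1}g'$,
\[
xx'x^{-1}x'^{-1}=gg'g^{-1}g'^{-1}=(i\ \ g(i)\ \ g'(i)).
\]
For $j,j'\neq i$, define the cost of the triple $(i,j,j')$ to be $|(i\ j\ j')|_v^2$ if $j\ne j'$, and $4$ if $j=j'$. Let $e_i$ be the expected cost of $(i,g(i),g'(i))$, and let $\beta_i$ be the probability that the quadruple is not good. By subadditivity,
\[
e_i\le16\,\bbE\left[\,|g_1^{-1}g_2|_v^2\ \middle|\ i\in\supp g_2\right]+4\beta_i .
\]
Each of the five pairs involving $h$ or $h'$ intersects with probability at most $sp$. For the pair $(g,g')$ we apply (D3) to the set $\supp g_1$, and use \eqref{rates}:
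\begin{align*}
\sum_ir_i\beta_i&\le5sp\cdot np+\bbE\sum_{i,j\in\supp g_1,\ i\ne j}\frac{N(i,j)}{r_i}\\
&\le np\left(5sp+2L\left(\frac{s^2}n+\frac1{sL^{20}}\right)\right)\le\frac{3np}{sL^{19}}.
\end{align*}
Since $g_2$ moves at most $s$ points, we obtain
\begin{equation}\label{ebar}
\bar e:=\frac1{np}\sum_ir_ie_i\le\frac{16s}{np}\,\mathcal E+\frac{12}{sL^{19}}.
\end{equation}

\medskip
\emph{Step 3: paths.} Consider the following chain on $[n]$. For each ordered pair $(i,j)$ with $i\ne j$, it can use this pair to jump from $i$ to $j$, or from $j$ to $i$, with probability $K(i,j)/(4p)$ in each direction. Otherwise it stays put. This chain is symmetric, stays put with probability at least $1/2$, and has spectral gap $\gamma/(2p)\ge1/(2L)$. So all its transition probabilities in $m=\lceil4L^2\rceil$ steps are at least $1/(2n)$.

Run the chain for $2m$ steps from a uniform point, and let $a,b,c$ be its positions at times $0,m,2m$. Whenever it uses a pair $(i,j)$, draw a fresh $g'\sim\mu_i$ and record the triple $(i,j,g'(i))$. By stationarity, the total cost $\mathcal C$ of the recorded triples has mean $m\bar e$. We claim that if $a,b,c$ are distinct, then
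\begin{equation}\label{path}
|(a\ b\ c)|_v^2\le(5m)^6\,\mathcal C .
\end{equation}
This is clear if some triple has a repeated point, because then $\mathcal C\ge4$. Otherwise the triples form a connected hypergraph on a set $S\ni a,b,c$ with $|S|\le5m$. The corresponding $3$-cycles generate the alternating group of $S$, which is transitive on the subsets of size $3$. Hence a word of length at most $\binom{|S|}3$ in these cycles sends the support of the first one to $\{a,b,c\}$. Conjugating by this word, we write $(a\ b\ c)^{\pm1}$ as a product of at most $|S|^3$ recorded cycles and inverses of recorded cycles. This proves \eqref{path}.

Every value of $(a,b,c)$ has probability at least $1/(4n^3)$. Taking expectations in \eqref{path} gives $\mathcal E_3\le CL^{14}\bar e$ for an absolute constant $C$. With \eqref{E3low} and \eqref{ebar},
\[
\frac kn\le CL^{14}\,\frac{16s}{np}\,\mathcal E+\frac{12C}{sL^5}.
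\]
The last term is $o(k/n)$. So $\mathcal E\ge kp/(32CsL^{14})$, and the proposition follows because $p\ge\gamma/2$. \qed

\medskip
From now on we set
\[
M=\left\lfloor\frac{n}{s^2L^{19}}\right\rfloor,\qquad\tmax=\left\lceil\frac{2sL^{16}}{\gamma}\right\rceil,\qquad D(t)=\log n!-H(X_t).
\]
Note that $M/n^{2/3}\to\infty$, because $s\le n^{1/7}$, and that $2M\le n/(sL^4)$.

\begin{corollary}\label{cor}
If $\ell(\lambda)>M$ then $\|\rho_\lambda(\mu)\|\le e^{-M\gamma/2}$. Moreover $\tent\le\tmax$.
\end{corollary}

\paragraph{Proof}
The first claim follows from Proposition \ref{low} if $\ell(\lambda)\le n/(sL^4)$, and from Proposition \ref{high} otherwise. The two propositions also give $\|\rho_\lambda(\mu)\|^{\tmax}\le n^{-2\ell(\lambda)}$ for every $\lambda$. By Plancherel's formula and \eqref{dim}, $\|f_{\tmax}\|_2^2\le2\sum_{k\geq 0}n^{-2k}\le3$. Jensen's inequality then gives $D(\tmax)\le\log3$. \qed

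\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}

\subsection{Concentration of information}

\begin{lemma}\label{conc}
The variable $\log f_t(X_t)$ has mean $D(t)$. Its variance is $o(n^{4/3})$, uniformly for $t\le\tmax$.
\end{lemma}

\paragraph{Proof}
The mean is $D(t)$ by definition. Let $X'$ be obtained from $X=X_t$ by replacing one step $g_u$ by an independent copy $g_u'$, and let $\Delta_u=\log f_t(X')-\log f_t(X)$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} bounds the variance by $\sum_{u\le t}\bbE\big[(\Delta_u)_+^2\big]$.

The permutation $X^{-1}X'$ is conjugate to $g_u^{-1}g_u'$. The number $Z$ of points that it moves therefore satisfies $\bbE Z^2\le4\,\bbE|\supp g|^2\le4snp$. At most $n^m$ permutations move exactly $m$ points. For $z\ge0$, we sum over the values $x'$ of $X'$ and $x$ of $X$, and bound $\bbP(X=x,X'=x')$ by $\mu^{*t}(x)$:
\[
\bbP(\Delta_u>2LZ+z)\le\sum_{m\ge2}\sum_{x'\in\Sn}n^m\cdot e^{-z}n^{-2m}\mu^{*t}(x')\le e^{-z}.
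\]
So $\bbE\big[(\Delta_u)_+^2\big]\le8L^2\,\bbE Z^2+4\le33snpL^2$, where we used $np\ge1$. Since $p\,\tmax\le3sL^{17}$, the variance is $O(s^2nL^{19})=O(n^{9/7}L^{19})$. \qed

\begin{corollary}\label{lower}
We have $d(\tent-1)\to1$.
\end{corollary}

\paragraph{Proof}
For $t=\tent-1$ we have $D(t)>n^{2/3}$. By Lemma \ref{conc}, with probability tending to $1$, $X_t$ lies in the set $\{f_t\ge\exp(n^{2/3}/2)\}$. By Markov's inequality, the $U_t$-measure of this set tends to $0$. \qed

\subsection{Bounding the error}

\begin{lemma}\label{error}\textbf{(Reduction to low levels)}
Fix $0<\epsilon<1$ and $C>0$. Let $t_0\le\tmax$ and $t$ be integers, depending on $n$, such that
\[
D(t_0)\le\frac{\epsilon ML}{8},\qquad t\ge t_0+\epsilon\,\tfix,\qquad\gamma t\ge L-C .
\]
Then $\|f_t-\Pi_Mf_t\|_1\to0$, and consequently
\begin{equation}\label{reduction}
d(t)=\frac12\,\bbE_{U_t}\Big|\sum_{k=1}^Mf_{t,k}\Big|+o(1).
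\end{equation}
The conditions on $t_0$ alone are always satisfied by $t_0=\tent$.
\end{lemma}

\paragraph{Proof}
The last sentence follows from Corollary \ref{cor} and $M/n^{2/3}\to\infty$. We truncate the density at time $t_0$, and let it evolve until time $t$:
\[
\psi=f_{t_0}\mathbf 1\left\{f_{t_0}\le n^{\epsilon M/4}\right\},\qquad\varphi(\sigma)=\sum_{x\in\Sn}\mu^{*(t-t_0)}(x)\,\psi(x^{-1}\sigma).
\]
Then $0\le\varphi\le f_t$ and $\varphi\le n^{\epsilon M/4}$. By Lemma \ref{conc} and Chebyshev's inequality,
\[
\delta=\|f_t-\varphi\|_1=\bbP\left(\log f_{t_0}(X_{t_0})>\epsilon ML/4\right)\longrightarrow0 .
\]
Let $R=\varphi-\Pi_M\varphi$. Since $\|\psi\|_2^2\le n^{\epsilon M/4}$, Corollary \ref{cor} gives
\[
\|R\|_2^2\le e^{-M\gamma(t-t_0)}\|\psi\|_2^2\le n^{-3\epsilon M/4},\qquad\text{and so}\qquad\|\varphi R^2\|_1\le n^{-\epsilon M/2}.
\]
By Fourier inversion and \eqref{dim}, $\|\Pi_M\varphi\|_\infty\le\sum_{\ell(\lambda)\le M}d_\lambda^2\le6n^{2M}$, and hence $\|R\|_\infty\le n^{3M}$. Fix an even $q\ge4$ so large that $r=2q/(q-1)\le2+\epsilon/6$. Then
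\[
\|R\|_r^r\le\|R\|_\infty^{r-2}\,\|R\|_2^2\le n^{-\epsilon M/4}\longrightarrow0 .
\]
Finally $\theta_t\le e^{C+1}$. By \eqref{proj} and Proposition \ref{Lq}, both $\|\Pi_Mf_t\|_q$ and $\|\Pi_{2M}f_t\|_q$ are at most
\[
A=2+2\sum_{k\ge1}\left(2qe^{C+2}\right)^kk^{-k/q},
\]
which is finite and does not depend on $n$. Lemma \ref{approx}, with $V=V_M$ and $W=V_{2M}$, now shows that $\|f_t-\Pi_Mf_t\|_1\to0$. Formula \eqref{reduction} follows from \eqref{proj}, since $d(t)=\frac12\|f_t-u_t\|_1$ and $f_{t,0}=1$. \qed

\subsection{Convergence of the low levels}

Let $T_k(z)=\sum_{i=0}^k\binom z{k-i}\frac{(-1)^i}{i!}$. We use two identities of Teyssier \cite[Lemma 4.3 and Proposition 4.5]{Tey20}. First, for fixed $k\ge1$ and large $n$, if $\sigma\in\Sn$ has a cycle of length greater than $k$, then
\begin{equation}\label{charlier}
\frac1{k!}\sum_{\lambda_1=n-k}d_{\lambda^*}\ch^\lambda(\sigma)=T_k(\Fix(\sigma)).
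\end{equation}
Second, for every integer $z\ge0$,
\begin{equation}\label{gen}
\sum_{k\ge1}e^{-kc}\,T_k(z)=F_c(z):=e^{-e^{-c}}(1+e^{-c})^z-1 .
\end{equation}

\begin{lemma}\label{poisson}
Assume that the shuffle is pseudorandom, fix $c\in\bbR$, and let $t=\lfloor(L+c)/\gamma\rfloor$. Then
\[
\frac12\,\bbE_{U_t}\Big|\sum_{k=1}^Mf_{t,k}\Big|\xrightarrow[n\to\infty]{}\dvt\left(\Poiss(1+e^{-c}),\Poiss(1)\right).
\]
\end{lemma}

\paragraph{Proof}
Fix $k$ and let $\lambda_1=n-k$. By Proposition \ref{low}, $\rho_\lambda(\mu)=(1-k\gamma)(I+o(1/t))$ in operator norm. Since $\gamma L\to0$,
\[
\rho_\lambda(\mu)^t=n^{-k}e^{-kc}\,(I+o(1)).
\]
The hook-length formula gives $d_\lambda\sim n^kd_{\lambda^*}/k!$. For any matrix $Y$, the function $\Tr(Y\rho_\lambda(\cdot))$ has $L^2$ norm at most $\|Y\|$. Therefore
\[
\Big\|f_{t,k}-\frac{e^{-kc}}{k!}\sum_{\lambda_1=n-k}d_{\lambda^*}\ch^\lambda\Big\|_2\longrightarrow0 .
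\]
A uniform permutation has a cycle longer than $k$ with probability at least $1-k/n$, and $U_t$ has density at most $2$. So \eqref{charlier} shows that $f_{t,k}-e^{-kc}T_k(\Fix)$ tends to $0$ in probability under $U_t$.

Under $U_t$, the number of fixed points converges in law to $\Poiss(1)$, because $\An$ is $(n-2)$-transitive. By Proposition \ref{Lq}, $\sum_{m<k\le M}\|f_{t,k}\|_2$ tends to $0$ as $m\to\infty$, uniformly in $n$. With \eqref{gen}, it follows that $\sum_{k=1}^Mf_{t,k}$ converges in law under $U_t$ to $F_c(\Poiss(1))$. This sum is bounded in $L^2$, so its first absolute moment converges as well. Finally,
\[
\bbE\,|F_c(\Poiss(1))|=\sum_{z\ge0}\left|e^{-1-e^{-c}}\frac{(1+e^{-c})^z}{z!}-\frac{e^{-1}}{z!}\right|,
\]
which is twice the announced distance. \qed

\subsection{Conclusion of the proof}

\paragraph{Proof of Theorem \ref{thm2}}
The first limit is Corollary \ref{lower}. For the second one, we show that every diffuse shuffle satisfies
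\begin{equation}\label{upper}
d\left(t_*+\epsilon\,\tfix\right)\longrightarrow0\qquad(0<\epsilon<1),
\end{equation}
where $t_*=\max(\tfix,\tent)$. Let $t=\lfloor t_*+\epsilon\,\tfix\rfloor$. Lemma \ref{error} applies with $t_0=\tent$ and with $\epsilon/2$ in place of $\epsilon$. Moreover $\gamma t\ge(1+\epsilon/2)L$, so $\theta_t\to0$. Proposition \ref{Lq} then gives $\sum_{k=1}^M\|f_{t,k}\|_2\to0$, and \eqref{upper} follows from \eqref{reduction}. \qed

\paragraph{Proof of Theorem \ref{thm1}}
Suppose first that $\limsup\tent/\tfix<1$. For $\epsilon$ small enough, Lemma \ref{error} applies with $t_0=\tent$ and $t=\lfloor(L+c)/\gamma\rfloor$. Together with Lemma \ref{poisson}, it gives \eqref{profile}.

We turn to the cutoff. The upper bound is contained in \eqref{upper}. For the lower bound we may pass to a subsequence, and assume that one of the following two cases holds for all $n$.
\begin{itemize}
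\item If $\tent>(1-\epsilon)\tfix$, then $(1-\epsilon)t_*<\tent$, and we use Corollary \ref{lower}.
\item If $\tent\le(1-\epsilon)\tfix$, then $t_*=\tfix$ and \eqref{profile} holds. As $d$ is non-increasing, for every $c\in\bbR$,
\[
\liminf_{n\to\infty}d\big((1-\epsilon)t_*\big)\ge\dvt\left(\Poiss(1+e^{-c}),\Poiss(1)\right).
\]
The right-hand side tends to $1$ as $c\to-\infty$. \qed
\end{itemize}

\section{Proof of Theorem \ref{thm3}}\label{sec5}

In this section the shuffle is balanced. A permutation $\tau$ places card $x$ at position $\tau(x)$. For a probability measure $\nu$ on $\Sn$, we set $D(\nu)=\log n!-H(\nu)$.

\subsection{Reordering moves through one position}

For $B\subset[n]$, let $H_B(\nu)$ be the conditional entropy of a deck of law $\nu$, given the cards lying at the positions outside $B$. It is non-decreasing in $B$. We use the following theorem of Bristiel and Caputo \cite{BC}: if $2\le m\le n$ and $B$ is a uniform subset of size $m$, then for every $\nu$,
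\begin{equation}\label{BC}
\log m!-\bbE\,H_B(\nu)\ge\frac{\log m!}{\log n!}\,D(\nu).
\end{equation}
Recall that $\mu_i$ is the law of $g$ given that $i\in\supp g$.

\begin{lemma}\label{reorder}\textbf{(Reordering lemma)}
For every $i\in[n]$ and every probability measure $\nu$ on $\Sn$,
\[
H(\mu_i*\nu)-H(\nu)\ge\frac{D(\nu)-n^{5/6}}{48n}.
\]
\end{lemma}

\paragraph{Proof}
Let $\nu'=\mu_i*\nu$, $\Gamma=H(\nu')-H(\nu)\ge0$ and $m=\lfloor n^{1/5}\rfloor$.

\medskip
\emph{Step 1: a stationary chain.} Start with $\tau_0\sim\nu'$. Given $\tau_{u-1}$, choose $h_u$ with probability
\[
\mu_i(h_u)\,\frac{\nu(h_u^{-1}\tau_{u-1})}{\nu'(\tau_{u-1})},
\]
choose $g_u\sim\mu_i$ independently, and set $\sigma_u=h_u^{-1}\tau_{u-1}$ and $\tau_u=g_u\sigma_u$. Then $\sigma_u\sim\nu$ and $\tau_u\sim\nu'$ for all $u$. Let $\bbP$ be the law of $(\tau_m,g_1,h_1,\dots,g_m,h_m)$. These variables determine all the others. Let $\bbQ=\nu'\otimes\mu_i^{\otimes2m}$. We have
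\[
\frac{d\bbP}{d\bbQ}=\prod_{u=1}^m\frac{\nu(\sigma_u)}{\nu'(\tau_u)}\qquad\text{$\bbP$-almost surely},
\]
so the relative entropy of $\bbP$ with respect to $\bbQ$ is $m\Gamma$. Hence, for every random variable $W\ge0$,
\begin{equation}\label{DV}
\bbE_\bbP\log W\le m\Gamma+\log\bbE_\bbQ W .
\end{equation}

\medskip
\emph{Step 2: overlaps.} Say that an index $u$ is \emph{clean} if each of $g_u$ and $h_u$ has a support which meets the supports of the other $2m-1$ permutations only at $i$. Let $Z$ be the number of indices which are not clean.

List the $2m$ permutations in a fixed order. Let $Z'$ count those whose support meets an earlier support outside $i$, and let $Z''$ count those whose support meets a later one outside $i$. Then $Z\le Z'+Z''$. Under $\mu_i$, a given point $j\ne i$ is moved with probability $N(i,j)/p\le s/n$. Revealing the permutations one at a time, we get
\[
\bbE_\bbQ\,m^{Z'}\le\left(1+m\cdot\frac{2ms^2}{n}\right)^{2m}\le\exp\left(\frac{4m^3s^2}{n}\right)\le e,
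\]
and likewise for $Z''$. By \eqref{DV},
\begin{equation}\label{Z}
\bbE_\bbP[Z]\log m\le2(m\Gamma+1).
\end{equation}

\medskip
\emph{Step 3: reordering.} Let $y_u=g_uh_u^{-1}$ and $w=y_m\cdots y_1$, so that $\tau_m=w\tau_0$. Set
\[
a_u=g_u^{-1}(i),\qquad b_u=h_u^{-1}(i),\qquad S_u=(\supp g_u\cup\supp h_u)\setminus\{i\},\qquad A=\{a_1,\dots,a_m\}.
\]
If $u$ is clean, then $y_u(a_u)=i$ and $y_u(i)=b_u$, and no other factor of $w$ moves a point of $S_u$.

Say that $u$ is \emph{free} if $1<u<m$ and the indices $u-1,u,u+1$ are all clean. The number $F$ of free indices is at least $m-2-3Z$. Permute the pairs $(g_u,h_u)$ among the free indices, keeping $\tau_m$ fixed. This preserves $\bbQ$, the set $A$, and the sets of clean and of free indices. We claim that the $F!$ permutations $w$ obtained in this way are distinct, and agree outside $A$.

They are distinct because $w(a_u)=b_{u+1}$ whenever $u$ and $u+1$ are clean. This relation recovers the free pairs from $w$, one after the other. To see that they agree outside $A$, follow a point $z\notin A$ under $y_1,y_2,\dots$.
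\begin{itemize}
\item If $z\in S_u$ for a clean $u$, then $w(z)=y_u(z)$, wherever this pair is placed.
\item Otherwise $z$ is moved only by factors which are not clean, unless at some moment it sits at $i$ just before a clean factor $y_u$. The first time this happens, either $u=1$ or $u-1$ is not clean, since after a clean factor the point at $i$ is one which started in $A$. So $u$ is not free, and $w(z)=b_u$ does not depend on the reordering.
\end{itemize}

We have thus obtained $F!$ distinct decks $\tau_0=w^{-1}\tau_m$, which have the same cards at the positions outside $A$. Let $\nu'_A(\tau)$ be the conditional probability of $\tau$ under $\nu'$, given its cards at the positions outside $A$, with $\nu'_A(\tau)=0$ if $\nu'(\tau)=0$. The values of $\nu'_A$ on these $F!$ decks add up to at most $1$. Therefore $\bbE_\bbQ[F!\,\nu'_A(\tau_0)]\le1$.

Under $\bbP$, the set $A$ is independent of $\tau_0$. So \eqref{DV} gives
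\begin{equation}\label{HA}
\bbE_\bbP\,H_A(\nu')\ge\bbE_\bbP\log F!-m\Gamma\ge\log m!-\left(2+3\,\bbE_\bbP Z\right)\log m-m\Gamma .
\end{equation}

\medskip
\emph{Step 4: comparison with a uniform set.} Under $\bbP$, the points $a_u$ are independent and uniform on $[n]\setminus\{i\}$. So $A$ can be enlarged to a uniform subset of $[n]\setminus\{i\}$ of size $m$. With $B$ as in \eqref{BC},
\[
\bbE_\bbP\,H_A(\nu')\le\frac{\bbE\,H_B(\nu')}{1-m/n}\le\bbE\,H_B(\nu')+1 .
\]
We combine this with \eqref{BC}, \eqref{Z} and \eqref{HA}, and use $\log m!/\log n!\ge m/(6n)$:
\[
\frac m{6n}\,D(\nu')\le7m\Gamma+2\log m+7 .
\]
Since $D(\nu')=D(\nu)-\Gamma$ and $6n(2\log m+7)/m\le n^{5/6}$, we get $D(\nu)\le48n\Gamma+n^{5/6}$. \qed

\subsection{Conclusion of the proof}

By (D1) we have $\sum_ip\mu_i\le s\mu$. Thus $\mu$ is a mixture in which each $\mu_i$ has weight $p/s$, the remaining weight being carried by some other probability measure. Entropy is concave and does not decrease under convolution, so Lemma \ref{reorder} gives
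\[
D(t+1)\le D(t)-\frac{p}{48s}\left(D(t)-n^{5/6}\right).
\]
By induction,
\[
D(t)\le n^{5/6}+nL\exp\left(-\frac{pt}{48s}\right).
\]
Now suppose that $s=o(L/\log L)$, and let $t_0=\lfloor\tfix/3\rfloor\le\tmax$. Then $pt_0\sim L/3$, so $pt_0/(s\log L)\to\infty$ and $D(t_0)\le nL^{-30}$. As $s\le L$, this is less than $ML/16$. Lemma \ref{error} therefore applies with $\epsilon=1/2$ and $t=\lfloor(L+c)/\gamma\rfloor$, and Lemma \ref{poisson} gives \eqref{profile}. \qed

\end{document}
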